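\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\GG}{\mathrm{G}}
\newcommand{\Fr}{\mathrm{Fr}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Pf}{Pf}

\begin{document}

\title{Specialization results at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a number field and $E/k(T)$ a finite Galois extension of group $G$ with $E/k$ regular. Legrand constructed specializations of $E/k(T)$ with group $G$ and specified tame inertia groups at finitely many good primes. We give a fixed point criterion for specifying inertia and Frobenius at arbitrary primes, wild ramification included. Once $k$ is large enough, the criterion is also necessary at every prime. Two applications follow. First, every finite group has, over some number field, a regular realization whose specializations have any locally possible inertia groups at any finite set of primes. Second, the alternating group $A_n$ has such a realization over every number field, and every Grunwald problem for $A_n$ has a solution. To prove this, we solve Noether's problem for $A_n$.
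\end{abstract}

\maketitle

\section{Introduction}

A strong form of the {\it Inverse Galois Problem} over a number field $k$ asks for a Galois extension of $k$ with a given group $G$ and a given local behavior at finitely many primes. When the completions themselves are prescribed, this is the {\it Grunwald problem}. It has a solution if $G$ has a generic extension over $k$ \cite[theorem 5.9]{Sal82}. By recent work of Demeio \cite{Dem26}, it also has one if $G$ is solvable and there is no Brauer--Manin obstruction.

For many other groups, the only available method is to specialize a Galois extension $E/k(T)$ of group $G$ with $E/k$ regular. Let $t_1,\dots,t_r$ be its branch points and let $g_i$ generate an inertia group at $t_i$. Building on work of Beckmann \cite{Bec91}, Legrand proved the following \cite[theorem 1]{Leg16}. Take finitely many primes $\PP$ outside a finite list $\cS_{\rm exc}$. For each of them, choose an exponent $a$ and a branch point $t_i$ such that $k(t_i)$ has a prime of residue degree $1$ above $\PP$. Then infinitely many specializations $E_{t_0}/k$ have group $G$ and the chosen inertia group $\langle g_i^a\rangle$ at each $\PP$.

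D\`ebes and Ghazi prescribe the Frobenius at large unramified primes \cite{DG12}. K\"onig, Legrand and Neftin describe decomposition groups and completions at ramified primes \cite{KLN19}; see also \cite{KN22,KN23}. In all these specialization theorems, the primes dividing $|G|$ and the primes at which branch points meet are excluded, and so wild ramification is not reached. Nor can the excluded primes simply be put back, since some of them may ramify in every specialization \cite{PV05}.

Our main result, in \S3, excludes no prime. It replaces the branch points by fixed points in characteristic $p$. Let $X$ be the smooth projective curve with function field $E$, on which $G$ acts on the right. By a {\it model} at $\PP$ we mean a $G$-equivariant model of $X$ over the integers of $k_\PP$. By a {\it germ} of a model we mean either a smooth point of its geometric special fiber or one of the two analytic branches at a node of that fiber. Both $G$ and the Frobenius $\Fr$ act on germs. See \S2.2 for the details.

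\vspace{3mm}
\noindent
{\bf Theorem 1} (corollary \ref{global}) {\it Let $\cS$ be any finite set of primes of $k$. For each $\PP\in\cS$, let $I_\PP$ be a subgroup of $G$ and $\phi_\PP$ an element of its normalizer. Assume that some model at $\PP$ has a germ $\xi$ such that

\noindent
- $I_\PP$ fixes $\xi$ and $\Fr(\xi)=\xi\phi_\PP$,

\noindent
- $I_\PP$ is not trivial if $\xi$ lies at a node of thickness $1$.

\vspace{1mm}
\noindent
Then, for infinitely many $t_0\in k$, the specializations $E_{t_0}/k$ are linearly disjoint and satisfy:

\noindent
{\rm (1)} $\Gal(E_{t_0}/k)=G$,

\noindent
{\rm (2)} for each $\PP\in\cS$, some prime above $\PP$ has inertia group $I_\PP$ and Frobenius coset $\phi_\PP I_\PP$.

\vspace{1mm}
\noindent
Conversely, if a specialization satisfies {\rm (2)} at $\PP$, then every semistable model without inversion at $\PP$ has such a germ.}

\vspace{3mm}

Semistable models without inversion exist at all good primes. After a finite extension of $k$ they exist at all primes, and theorem 1 then determines exactly which inertia groups and Frobenius cosets occur. Over $k$ itself, theorem 1 gives Legrand's conclusion with $\cS_{\rm exc}$ reduced to the primes that ramify in the residue field of $E$ at $t_i$ (corollary \ref{branch}). It also produces non cyclic inertia groups, which no branch point can account for.

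Our first application, in \S4, shows that a suitable choice of $E/k(T)$ removes every restriction, both on the primes and on the inertia groups. Call a finite group {\it $p$-inertial} if it has a normal Sylow $p$-subgroup with cyclic quotient. Every inertia group at a prime above $p$ is $p$-inertial.

\vspace{3mm}
\noindent
{\bf Theorem 2} (theorem \ref{universal}) {\it For every finite group $G$, there are a number field $k_0$ and a Galois extension $E/k_0(T)$ of group $G$, with $E/k_0$ regular, which have the following property. Let $k$ be any number field containing $k_0$ and $\cS$ any finite set of primes of $k$. For each $\PP\in\cS$, of residue characteristic $p$, let $I_\PP$ be any $p$-inertial subgroup of $G$. Then infinitely many specializations of $Ek/k(T)$ have group $G$ and inertia group $I_\PP$ at each $\PP\in\cS$.}

\vspace{3mm}

Moret-Bailly \cite{MB90} realizes any finite group with given local behavior over an extension of the base field which depends on the local data. In theorem 2, the field $k_0$ depends only on $G$.

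Our second application, in \S5, concerns the alternating groups, for which no extension of the base field is needed.

\vspace{3mm}
\noindent
{\bf Theorem 3} (theorems \ref{noether} and \ref{An}) {\it Let $k$ be a number field and $n\geq 3$.

\noindent
{\rm (1)} The field $k(x_1,\dots,x_n)^{A_n}$ is purely transcendental over $k$.

\noindent
{\rm (2)} Every Grunwald problem for $A_n$ over $k$ has a solution.

\noindent
{\rm (3)} There is a Galois extension $E/k(T)$ of group $A_n$, with $E/k$ regular, whose specializations of group $A_n$ realize any locally possible inertia groups at any finite set of primes of $k$.}

\vspace{3mm}

Part (1) answers {\it Noether's problem} for $A_n$, and we prove it over every field of characteristic different from $2$. The case $n=5$ is due to Maeda \cite{Mae89}. For $n\geq 6$, even the existence of a generic extension is listed as unknown in \cite[\S1.1]{KLN19}, and we are not aware of a later solution. The proof uses Moser's matrices for the Calogero--Moser system \cite{Mos75} and their classical self-duality \cite{KKS78,Wil98}.

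These results have two limits. At a prime with no semistable model without inversion, we prove only that the criterion of theorem 1 is sufficient. Moreover we do not control the field $k_0$ of theorem 2, and we do not solve the Grunwald problem for an arbitrary group. On the other hand, the inertia groups in theorem 2 and in part (3) of theorem 3 cannot in general be replaced by completions. If $G$ has a non cyclic abelian subgroup, no single regular realization over $k(T)$ solves all Grunwald problems \cite[\S1.3.2]{KLN19}.

\section{Preliminaries on specializations and models}

Throughout this section and the next one, $k$ is a number field and $E/k(T)$ is a finite Galois extension of group $G$ with $E/k$ regular, {\it i.e.} $E\cap\overline{k}=k$. Let $f:X\to\mathbb{P}^1$ be the corresponding cover of smooth projective curves. The absolute Galois group of a field $F$ is written $\GG_F$.

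\subsection{Basics on specializations}

\subsubsection{Specialization morphisms}
Let $W'\to W$ be a right $G$-torsor over a variety, $F$ an extension of the base field and $t\in W(F)$. Pick a point $x\in W'(\overline{F})$ above $t$. The formula
$$\sigma(x)=x\,\rho_t(\sigma)\qquad(\sigma\in\GG_F)$$
defines a morphism $\rho_t:\GG_F\to G$, the {\it specialization morphism} at $t$. Changing $x$ conjugates it in $G$. All morphisms from Galois groups are understood to be continuous. We use Krasner's lemma in the following standard form.

\vspace{1.5mm}
\noindent
(Kr) {\it If $F$ is complete for a non trivial absolute value, then the conjugacy class of $\rho_t$ is a locally constant function of $t\in W(F)$.}
\vspace{1.5mm}

This applies to $f$ away from its branch points. For such a point $t_0\in\mathbb{P}^1(k)$, the {\it specialization} $E_{t_0}$ is the fixed field of $\ker\rho_{t_0}$.

\begin{lemma}\label{hilbert}
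Let $\cS$ be a finite set of primes of $k$. For each $\PP\in\cS$, let $t_\PP\in\mathbb{P}^1(k_\PP)$ be a point which is not a branch point. Then there are infinitely many $t_0\in k$ such that the extensions $E_{t_0}/k$ are linearly disjoint with group $G$ and, for each $\PP\in\cS$, the restriction of $\rho_{t_0}$ to $\GG_{k_\PP}$ is conjugate to $\rho_{t_\PP}$.
\end{lemma}

\begin{proof}
By (Kr), the local conditions hold on a non empty open subset of $\prod_{\PP\in\cS}k_\PP$. Every Hilbert subset of $k$ is dense in this product \cite[lemma 3.4]{Gey78}. Since $E/k$ is regular, for each finite extension $L/k$ one has $\Gal(E_{t_0}L/L)=G$ on some Hilbert subset of $k$. Choose the points one after the other, with $L$ the compositum of the previous specializations.
\end{proof}

\subsubsection{Types}
A {\it type} is a couple $(I,\phi)$, where $I$ is a subgroup of $G$ and $\phi\in G$ normalizes $I$. A morphism $\GG_{k_\PP}\to G$ {\it has type $(I,\phi)$} if one of its conjugates maps the inertia group onto $I$ and the Frobenius elements into $\phi I$.

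\subsection{Models and germs}
Fix a prime $\PP$ of $k$ and set $K=k_\PP$. Let $R$ be the valuation ring of $K$, $\pi$ a uniformizer, $\kappa$ the residue field and $\Fr\in\GG_\kappa$ the Frobenius. Let $K^{\rm ur}$ be the maximal unramified extension of $K$.

A {\it model} at $\PP$ is a flat projective $R$-scheme $\cX$ with generic fiber $X_K$ to which the action of $G$ extends. A {\it germ} of $\cX$ is either a smooth closed point of $\cX_{\overline\kappa}$, or a node (ordinary double point) of $\cX_{\overline\kappa}$ together with one of the two analytic branches through it. The actions of $G$ and $\GG_\kappa$ on germs commute.

Let $R'$ be a finite unramified extension of $R$ such that a given germ is defined over its residue field. The completed local ring of $\cX_{R'}$ at the underlying point is then
\begin{equation}\label{rings}
R'[[u]]\qquad\text{or}\qquad R'[[u,v]]/(uv-\pi^n),
\end{equation}
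according as this point is smooth or a node \cite[\S10.3]{Liu02}. The integer $n\geq 1$ is the {\it thickness} of the node.

\begin{definition}\label{carry}
(1) A germ $\xi$ {\it carries} the type $(I,\phi)$ if

(a) $\xi g=\xi$ for each $g\in I$,

(b) $\Fr(\xi)=\xi\phi$,

(c) $I\neq\{1\}$ in case $\xi$ lies at a node of thickness $1$.

\noindent
(2) The model $\cX$ is {\it semistable} if each closed point of $\cX_{\overline\kappa}$ is smooth or a node. It is {\it without inversion} if no element of $G\times\GG_\kappa$ exchanges the two germs at a node.
\end{definition}

As in \cite{Leg16}, call $\PP$ {\it good} if it does not divide $|G|$, no two branch points meet modulo $\PP$, there is no vertical ramification at $\PP$, and $\PP$ is unramified in the field generated by the branch points. All but finitely many primes are good. The next lemma collects standard facts.

\begin{lemma}\label{models}
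{\rm (1)} At every prime there is a regular model. On such a model, each point of $X(K^{\rm ur})$ reduces to a smooth point.

\noindent
{\rm (2)} At a good prime there is a smooth model, and the ramification points of $f$ are rational over $K^{\rm ur}$.

\noindent
{\rm (3)} There is a finite extension $k'/k$ such that, over every finite extension of $k'$, there is a semistable model without inversion at every prime.
\end{lemma}

\begin{proof}
Let $\cX_0$ be the normalization of $\mathbb{P}^1_R$ in $EK$. It is a model.

(1) Lipman's desingularization process \cite[\S8.3.4]{Liu02} is canonical, so it turns $\cX_0$ into a regular model. Regularity persists under unramified base change, and a section of a regular model lies in the smooth locus \cite[\S9.1]{Liu02}.

(2) The closure of the branch locus in $\mathbb{P}^1_R$ is \'etale over $R$. By purity, $\cX_0\to\mathbb{P}^1_R$ is \'etale outside this closure. By Abhyankar's lemma \cite[\S2.3]{GM71}, it is \'etale locally a Kummer cover along it. Hence $\cX_0$ is smooth over $R$ and its reduced ramification locus is \'etale over $R$.

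(3) The required property is preserved by base change, and smooth models have it. So it suffices to obtain it over a finite extension of $K$ at each of the finitely many primes that are not good. Mark $X$ with a finite $G$-stable set of at least three points. Over a finite extension of $K$, the marked curve has a unique stable model \cite{Knu83}, to which the action of $G$ therefore extends. On its minimal desingularization, all nodes have thickness $1$. Make a ramified quadratic base change and blow up all the nodes. At each node of the resulting semistable model, exactly one of the two germs lies on an exceptional curve of this last blow-up. Hence there is no inversion.
\end{proof}

\subsection{A necessary condition at one prime}

\begin{proposition}\label{necessary}
Let $\cX$ be a semistable model without inversion at $\PP$ and let $t\in\mathbb{P}^1(K)$ be a point which is not a branch point. If $\rho_t$ has type $(I,\phi)$, then some germ of $\cX$ carries $(I,\phi)$.
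\end{proposition}

\begin{proof}
Choose $x\in X(\overline K)$ above $t$ so that $\rho_t$ maps inertia onto $I$ and Frobenius elements into $\phi I$. The reduction $\overline x$ of $x$ satisfies $\sigma(\overline x)=\overline x\rho_t(\sigma)$ for all $\sigma\in\GG_K$, where $\sigma$ acts through $\GG_\kappa$. As there is no inversion, any germ $\xi$ at $\overline x$ satisfies the same equalities. Taking $\sigma$ in the inertia group gives condition (a) of definition \ref{carry}, and taking a Frobenius element gives (b). If $I$ is trivial, then $x$ is rational over $K^{\rm ur}$. In that field $\pi$ is not a product of two elements of positive valuation, so $\overline x$ is not a node of thickness $1$.
\end{proof}

\section{Specializations with specified inertia and Frobenius}

We state the main result in \S3.1, compare it with Legrand's theorem in \S3.2 and prove it in \S3.3.

\subsection{Statement of the result}

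\subsubsection{Local result}

\begin{theorem}\label{local}
Let $\PP$ be any prime of $k$ and $(I,\phi)$ a type carried by a germ of some model at $\PP$. Then there is a point $t\in\mathbb{P}^1(k_\PP)$, not a branch point, such that $\rho_t$ has type $(I,\phi)$.
\end{theorem}

The order of $I$ may be divisible by the residue characteristic, and $G$ need not act faithfully on the special fiber.

\subsubsection{Global result}
Theorem \ref{local}, lemma \ref{hilbert} and proposition \ref{necessary} together give theorem 1:

\begin{corollary}\label{global}
Let $\cS$ be a finite set of primes of $k$, each given with a type $(I_\PP,\phi_\PP)$ carried by a germ of some model at $\PP$. Then, for infinitely many $t_0\in k$, the extensions $E_{t_0}/k$ are linearly disjoint, have group $G$ and have type $(I_\PP,\phi_\PP)$ at each $\PP\in\cS$.

If $\cX$ is a semistable model without inversion at $\PP$, then the types at $\PP$ of the specializations of $E/k(T)$ at non branch points are exactly the types carried by the germs of $\cX$.
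\end{corollary}

\subsection{Examples}

\subsubsection{Inertia groups coming from branch points}

\begin{corollary}\label{branch}
Let $x\in X(\overline k)$ and let $I$ be a subgroup of the stabilizer of $x$ in $G$. Let $\PP$ be a prime which is unramified in $k(x)$ and has a prime of residue degree $1$ above it in $k(f(x))$. Then, for some $\phi\in G$, the type $(I,\phi)$ is carried by a germ of a model at $\PP$. If $x\in X(k)$, one may take $\phi=1$.
\end{corollary}

\begin{proof}
Embed $\overline k$ in $\overline K$ so that $f(x)\in\mathbb{P}^1(K)$. Then $x\in X(K^{\rm ur})$ and $\Fr(x)=x\phi$ for some $\phi\in G$. The points $x$ and $\Fr(x)$ have the same stabilizer, so $\phi$ normalizes it. This stabilizer is cyclic, so $\phi$ also normalizes $I$. By part (1) of lemma \ref{models}, $x$ reduces to a smooth point of a regular model, and this point carries $(I,\phi)$.
\end{proof}

Take $x$ above a branch point $t_i$. Good primes are unramified in $k(x)$ by part (2) of lemma \ref{models}. So corollaries \ref{global} and \ref{branch} contain \cite[theorem 1]{Leg16}, without its integrality condition on $t_i$ and $1/t_i$.

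They also apply to primes that are not good. For instance, let $k=\Q$ and $G=S_n$, and suppose that the inertia group at a rational branch point is generated by an $n$-cycle. This is the case for the trinomials of \cite[\S3.2.1]{Leg16}. The completion of $E$ there is the splitting field of some polynomial $Y^n-cs$ over $\Q((s))$, with $c\in\Q^\times$, so $\Q(x)=\Q(\mu_n)$. Hence any power of an $n$-cycle may be prescribed as an inertia generator at all primes not dividing $n$, and not only at the primes $p>n$.

\subsubsection{A non cyclic inertia group}
Let $G=S_3$ act on $E=\Q(\lambda)$ through $\lambda\mapsto 1-\lambda$ and $\lambda\mapsto 1/\lambda$. The projective line over $\mathbb{Z}_p$ is a smooth model at every prime $p$, so corollary \ref{global} determines all types at all primes. Modulo $3$, the point $\lambda=-1$ is fixed by the whole group. Hence $S_3$ is the inertia group at $3$ of some specializations.

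\subsection{Proof of theorem \ref{local}}
Let $\xi$ be a germ of a model $\cX$ which carries $(I,\phi)$, and set $e=|I|$. We construct an invariant function near $\xi$ and take a point at which its value is a uniformizer. The function is built from norms of a local parameter, as in the classical computation of quotients of smooth and semistable curves \cite{Sam66}, \cite[appendix]{Ray90}.

\subsubsection{An invariant function}
Let $K'/K$ be the unramified extension whose degree is the order of $\phi$ modulo $I$. Denote its Galois group by $\Gamma$, its valuation ring by $R'$ and its residue field by $\kappa'$. Since $\Fr^j(\xi)=\xi\phi^j$ for all $j$, the germ $\xi$ is defined over $\kappa'$. Let $B$ be the corresponding ring \eqref{rings}.

The group $G\times\Gamma$ acts on functions on $\cX_{R'}$. Consider its subgroup
$$D=\{(g,\Fr^j)\ :\ j\in\mathbb{Z},\ g\in\phi^jI\},$$
which is an extension of $\Gamma$ by $I$. By conditions (a) and (b), $D$ preserves the germ $\xi$. So it acts on $B$ by local $R$-automorphisms, and on $R'\subset B$ through $\Gamma$.

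Let $d\in D$. In the smooth case, $d$ induces an automorphism of $\kappa'[[u]]$. Hence $d(u)\equiv\lambda_du$ modulo $(\pi,u^2)$ for some $\lambda_d\in\kappa'^\times$. In the nodal case, $B$ is a normal domain and $(\pi,u)$ is its only prime of height one containing $u$. This prime corresponds to one of the two germs at the node, so $d$ preserves it. Thus $d(u)$ and $u$ have the same divisor, and $d(u)/u$ is a unit of $B$. Let $\lambda_d\in\kappa'^\times$ be its residue.

For $\sigma\in\Gamma$, let $D_\sigma\subset D$ be the fiber above $\sigma$. By linear independence of the automorphisms of $\kappa'$, there is some $a\in R'$, with residue $\overline a$, such that
$$\lambda:=\sum_{\sigma\in\Gamma}\sigma(\overline a)\prod_{d\in D_\sigma}\lambda_d\neq 0 .$$
Set
$$U=\sum_{\sigma\in\Gamma}\sigma(a)\prod_{d\in D_\sigma}d(u)\in B.$$
The group $D$ permutes the terms of this sum, so $U$ is $D$-invariant.

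\subsubsection{A totally ramified point}
Let $C$ be the quotient of $B/(U-\pi)$ by its $\pi$-power torsion. The group $D$ acts on $C$.

\begin{lemma}\label{dvr}
The ring $C$ is the valuation ring of a totally ramified extension $L/K'$ of degree $e$.
\end{lemma}

\begin{proof}
In the smooth case, $U\equiv\lambda u^e$ modulo $(\pi,u^{e+1})$. By the Weierstrass preparation theorem, $B/(U-\pi)$ is free of rank $e$ over $R'$, and so equals $C$. If $e=1$, we are done. If $e\geq 2$, then $U\in(\pi,u)^2$, so $U-\pi$ and $u$ form a regular system of parameters of $B$. Hence $C$ is a discrete valuation ring with residue field $\kappa'$.

In the nodal case, $U=\varepsilon u^e$, where $\varepsilon$ is a unit with residue $\lambda$. Lift $\varepsilon$ to $R'[[u,v]]$. Condition (c) says that $en\geq 2$. Therefore
$$\pi-\varepsilon u^e,\qquad v-\varepsilon^nu^{en-1},\qquad u$$
form a regular system of parameters of $R'[[u,v]]$. The quotient $C'$ by the first two is a complete discrete valuation ring with residue field $\kappa'$, in which $\pi$ has valuation $e$. One has $uv=\pi^n$ in $C'$, so $C'$ is the quotient of $B/(U-\pi)$ by $v-\varepsilon^nu^{en-1}$. In $B/(U-\pi)$ this element is killed by $u$, hence by $\pi$. Thus $C=C'$.
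\end{proof}

\subsubsection{Conclusion}
The map $B\to C$ defines a point $x\in X(L)$. By construction, $d(x)=xg$ for each $d=(g,\sigma)\in D$.

The uncompleted local ring of $\cX_{R'}$ already maps onto $C$, because its image contains $R'$ and a uniformizer of $C$. So the closed point of $X_{K'}$ underlying $x$ determines the kernel of $B\to C$, and hence the value $\pi$ of $U$ in $C$. Now keep $u$ and $U$ fixed and let $\pi$ run through the uniformizers of $R$, rescaling $v$ by a unit in the nodal case. This gives infinitely many distinct closed points. We may therefore assume that $x$ is not a ramification point of $f$.

Then $D$ acts faithfully on $L$: if $(g,\sigma)$ acts trivially, then $\sigma=1$ and $xg=x$, so $g=1$. By lemma \ref{dvr}, $[L:K]=e\,|\Gamma|=|D|$. Hence $L/K$ is Galois with group $D$ and inertia group $I\times\{1\}$. The point $t=f(x)$ is fixed by $D$, so it lies in $\mathbb{P}^1(K)$. Finally $\rho_t$ is the composite $\GG_K\to D\to G$, which has type $(I,\phi)$. \qed

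\section{Extensions with no exceptional prime}

\subsection{Statement of the result}

\begin{theorem}\label{universal}
Let $G$ be a finite group. There are a number field $k_0$ and a Galois extension $E/k_0(T)$ of group $G$, with $E/k_0$ regular, such that the following holds. Let $k/k_0$ be a finite extension and $\cS$ a finite set of primes of $k$. For each $\PP\in\cS$, of residue characteristic $p$, let $I_\PP$ be a $p$-inertial subgroup of $G$. Then, for infinitely many $t_0\in k$, the specializations of $Ek/k(T)$ at $t_0$ are linearly disjoint and satisfy:

\noindent
{\rm (1)} their Galois group is $G$,

\noindent
{\rm (2)} for each $\PP\in\cS$, the inertia and decomposition groups at some prime above $\PP$ are both equal to $I_\PP$.
\end{theorem}

By corollary \ref{global}, it suffices to find a cover for which every $p$-inertial subgroup fixes a rational germ at every prime above $p$. We treat one subgroup in \S4.2 and patch the resulting covers in \S4.3.

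\subsection{The case of one $p$-inertial group}
Let $w$ be a valuation of $\Qb$ with $w(p)=1$ and let $\eta$ be an irrational real number. Define a valuation $w_\eta$ of $\Qb(Z)$ by
$$w_\eta\Big(\sum_i a_iZ^i\Big)=\min_i\,(w(a_i)+i\eta).$$
Since $w$ has value group $\Q$, the minimum is attained only once. So the residue field of $w_\eta$ is $\overline{\mathbb{F}}_p$.

\begin{lemma}\label{tooth}
Let $I$ be a $p$-inertial group. There are an irrational number $\eta$ and an epimorphism $\GG_{\Qb(Z)}\to I$ which, for every $w$ as above, maps the decomposition group of $w_\eta$ onto $I$.
\end{lemma}

\begin{proof}
Write $I=P\rtimes\mu_m$, where $P$ is a $p$-group and $p\nmid m$. Let $\Phi$ be the Frattini subgroup of $P$. Choose $s$ prime to $p$ and so large that the module $P/\Phi$ is a quotient of $\mathbb{F}_p[\mu_m]^s$. Let $z^m=Z$ and set
$$F=\Qb\big(z,\ \sqrt[p]{1-\zeta z}\ \ (\zeta\in\mu_{ms})\big).$$
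By Kummer theory and the Schur--Zassenhaus theorem, $F/\Qb(Z)$ is Galois with group $\mathbb{F}_p[\mu_m]^s\rtimes\mu_m$. This group has $I/\Phi$ as a quotient.

Take $\eta$ irrational with $0<\eta<1/s$. We claim that $w_\eta$ has only one prolongation to $F$. It is totally ramified in $\Qb(z)$, where its prolongation $\omega$ is given by $\omega(\sum a_iz^i)=\min(w(a_i)+i\eta/m)$. It remains to show that a product
$$h=\prod_{\zeta\in\mu_{ms}}(1-\zeta z)^{n_\zeta}\qquad(0\leq n_\zeta<p,\ \text{not all }n_\zeta\text{ zero})$$
is never a $p$-th power in the completion of $\Qb(z)$.

The derivation $\partial=z\,d/dz$ satisfies $\omega(\partial g)\geq\omega(g)$ for all $g$, and so it extends to the completion with the same property. If $h=g^p$, then $\omega(\partial h/h)=\omega(p\,\partial g/g)\geq 1$. On the other hand,
$$\frac{\partial h}{h}=-\sum_\zeta\frac{n_\zeta\,\zeta z}{1-\zeta z}=\frac{H(z)}{1-z^{ms}},$$
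where $H$ is a polynomial of degree at most $ms$ with integral coefficients. The roots of unity $\zeta$ remain distinct modulo $w$, so $H$ is not zero modulo $w$. Hence $\omega(\partial h/h)\leq s\eta<1$. This proves the claim.

By Tsen's theorem, $\GG_{\Qb(Z)}$ is projective \cite[I.5.9 and II.3]{Ser97}. So the epimorphism onto $I/\Phi$ given by $F$ lifts to a morphism to $I$. The image $J$ of the decomposition group satisfies $J\Phi=I$. Then $(J\cap P)\Phi=P$, whence $P\subset J$ and $J=I$.
\end{proof}

\subsection{Proof of theorem \ref{universal}}
We may assume that $G$ is not trivial. Let $(p_1,I_1),\dots,(p_l,I_l)$ be the couples $(p,I)$ such that $p$ divides $|G|$ and $I$ is a $p$-inertial subgroup of $G$. For all other primes $p$, the $p$-inertial subgroups of $G$ are cyclic.

\subsubsection{A family of covers}
By the Riemann existence theorem, there is a connected $G$-cover $Y_0\to\mathbb{P}^1$ over $\Qb$ such that every cyclic subgroup of $G$ fixes a ramification point. For instance, use all the couples $(g,g^{-1})$ with $g\neq 1$ as branch cycles.

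For $1\leq j\leq l$, let $Y_j\to\mathbb{P}^1$ be the possibly disconnected $G$-cover defined by the morphism $\GG_{\Qb(Z)}\to I_j\subset G$ of lemma \ref{tooth}, and let $\eta_j$ be the corresponding irrational number. Write $\Qb(Z)=\Qb(T_j)$, where the coordinate $T_j$ is chosen so that $T_j=\infty$ is not a branch point.

Pick distinct points $a_1,\dots,a_l\in\Q$ which are not branch points of $Y_0$. Let $\mathcal{C}\to\mathbb{A}^1$ be the blow-up of $\mathbb{P}^1\times\mathbb{A}^1$, with coordinates $(T,\epsilon)$, at the points $(a_j,0)$. Identify $T_j$ with the coordinate $(T-a_j)/\epsilon$ on the $j$-th exceptional line. This line meets the $T$-line of the fiber $\mathcal{C}_0$ at $T_j=\infty$. Glue each $Y_j$ to $Y_0$ by a $G$-equivariant bijection between the fibers above this node. We obtain a connected $G$-cover $Y\to\mathcal{C}_0$ which is \'etale at the nodes.

Extend each branch point to a section of $\mathcal{C}$ by keeping its coordinate $T$ or $T_j$ constant. Let $\mathcal{D}$ be the union of these sections. All these data are defined over a number field $k_1$.

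We now use the deformation theorem for tame covers \cite{GM71,Wew99}. It says that a tame cover of a marked nodal curve which is \'etale at the nodes lifts uniquely along any deformation of the marked curve over a complete local ring. Thus $Y$ lifts over $k_1[[\epsilon]]$, together with its $G$-action. By Artin approximation \cite{Art69}, there is then a lift over an \'etale neighborhood of $\epsilon=0$. In other words, there are a connected curve $V$, \'etale over $\mathbb{A}^1_{k_1}$, a point $b_0\in V(k_1)$ above $0$, and a finite flat $G$-cover
$$\mathcal{Y}\to\mathcal{C}\times_{\mathbb{A}^1}V$$
with fiber $Y$ at $b_0$. It is a $G$-torsor outside $\mathcal{D}$ and is \'etale locally a Kummer cover along $\mathcal{D}$.

After shrinking $V$, each fiber $\mathcal{Y}_b$ with $b\neq b_0$ is a smooth $G$-cover of $\mathbb{P}^1$, and every cyclic subgroup of $G$ fixes one of its ramification points. Moreover $\mathcal{Y}_b$ is geometrically connected, because $Y$ is geometrically connected and reduced.

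\subsubsection{Choice of a fiber}
Let $1\leq j\leq l$. For each prime of $k_1$ above $p_j$, fix a prolongation $w$ to $\Qb$ with $w(p_j)=1$. Let $\Omega=\Omega_{j,w}$ be the completion of $\Qb(T_j)=\Qb(Z)$ at $w_{\eta_j}$.

In the chart with coordinates $(T_j,\epsilon)$, each $b\in V(\Qb)$ gives an $\Omega$-point $(T_j,b)$ of $\mathcal{C}\times_{\mathbb{A}^1}V$ outside $\mathcal{D}$. By lemma \ref{tooth}, the specialization morphism at $(T_j,b_0)$ has image $I_j$, up to conjugation. By (Kr), the same holds at $(T_j,b)$ for all $b$ in some $w$-adic neighborhood $V_{j,w}$ of $b_0$ in $V(\Qb)$.

By the Riemann--Roch theorem, the smooth compactification of $V$ has a non constant function $h$, defined over $k_1$, whose only pole is $b_0$. Since $w(|G|)>0$, all the points of $h^{-1}(|G|^{-N})$ tend $w$-adically to $b_0$ as $N\to\infty$. There are only finitely many couples $(j,w)$. So, for $N$ large, this fiber of $h$ lies in every $V_{j,w}$. Let $b$ be one of its points and set $X=\mathcal{Y}_b$. Then all the $k_1$-conjugates of $b$ lie in every $V_{j,w}$.

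\subsubsection{Fixed germs}
Let $k_2$ be a finite extension of $k_1(b)$ over which all ramification points of $X$ are rational and $X$ has a semistable model without inversion at every prime (lemma \ref{models}). Let $\mathcal{Q}$ be a prime of $k_2$ above $p_j$ and $\cX$ such a model at $\mathcal{Q}$. We show that $I_j$ fixes a germ of $\cX$.

There is a $k_1$-embedding $\iota:k_2\to\Qb$ under which one of the chosen valuations $w$ induces $\mathcal{Q}$. It extends to an embedding of the completion of $k_2$ at $\mathcal{Q}$ into $\Omega=\Omega_{j,w}$. Since $\iota(b)\in V_{j,w}$, there are a point $x\in X(\overline\Omega)$ and an epimorphism $\rho:\GG_\Omega\to I_j$ such that $\sigma(x)=x\rho(\sigma)$ for all $\sigma$. The residue field of $\Omega$ is algebraically closed, so $\GG_\Omega$ acts trivially on the reduction of $x$ on $\cX$. This reduction is therefore fixed by $I_j$. As there is no inversion, $I_j$ fixes each germ at this point.

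We obtain finitely many germs, one for each couple $(j,\mathcal{Q})$. Adjoin roots of unity to $k_2$ to get a number field $k_0$ over whose residue fields these germs are defined. Let $E$ be the function field of $X$ over $k_0$.

Now let $k/k_0$ be finite, $\PP$ a prime of $k$ above $p$, and $I$ a $p$-inertial subgroup of $G$. If $p$ divides $|G|$ and $I$ is not trivial, one of the above germs carries the type $(I,1)$ after base change. In all other cases $I$ is cyclic, so it fixes a point of $X(k)$, and corollary \ref{branch} provides a germ carrying $(I,1)$. Corollary \ref{global} completes the proof. \qed

\section{Alternating groups}

\subsection{Statement of the results}

\subsubsection{Noether's problem}
Let $n\geq 2$ and $m=\lfloor n/2\rfloor$, and let $x_1,\dots,x_n$ be indeterminates over a field $k$ of characteristic different from $2$. Let $\Delta$ be the diagonal matrix with entries $x_1,\dots,x_n$. Let $M$ be the skew-symmetric matrix with entries
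$$M_{ij}=\frac{1}{x_i-x_j}\quad(i\neq j),\qquad M_{ii}=0.$$
Up to a scalar, $M$ is Moser's matrix \cite{Mos75} with all momenta equal to zero. It also appears in Mestre's construction of regular realizations of $A_n$ \cite{Mes90}. Define $c_1,\dots,c_m$ and $b_j$ by
$$\det(Z\cdot{\rm Id}-M)=Z^n+c_1Z^{n-2}+\dots+c_mZ^{n-2m},\qquad b_j=\tr(\Delta M^j).$$
Let $\mathbf{1}$ be the column vector with all entries $1$, and define $\delta$ as a Pfaffian:
$$\delta=\Pf(M)\ \text{ if $n$ is even},\qquad
\delta=\Pf\begin{pmatrix}M&\mathbf{1}\\-\mathbf{1}^{t}&0\end{pmatrix}\ \text{ if $n$ is odd}.$$

\begin{theorem}\label{noether}
The field $k(x_1,\dots,x_n)^{A_n}$ is generated over $k$ by the $n$ elements
$$c_1,\dots,c_{m-1},\qquad \delta,\qquad b_j\ \ (0\leq j<n,\ j\text{ even}).$$
In particular, it is purely transcendental over $k$.
\end{theorem}

\subsubsection{Local behavior}
Now let $k$ be a number field. A subgroup of $A_n$ is {\it locally possible at $\PP$} if it is the image of the inertia group under some morphism $\GG_{k_\PP}\to A_n$.

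\begin{theorem}\label{An}
Let $k$ be a number field and $n\geq 3$.

\noindent
{\rm (1)} Let $\cS$ be any finite set of places of $k$, each given with a morphism $\rho_v:\GG_{k_v}\to A_n$. Then there is an epimorphism $\GG_k\to A_n$ whose restriction to $\GG_{k_v}$ is conjugate in $A_n$ to $\rho_v$ for each $v\in\cS$.

\noindent
{\rm (2)} There is a Galois extension $E/k(T)$ of group $A_n$, with $E/k$ regular, such that the following holds. Let $\cS$ be any finite set of primes of $k$, each given with a subgroup $I_\PP\subset A_n$ which is locally possible at $\PP$. Then $E/k(T)$ has infinitely many linearly disjoint specializations with group $A_n$ and inertia group $I_\PP$ at each $\PP\in\cS$.
\end{theorem}

\subsection{Proof of theorem \ref{noether}}
A permutation of the $x_i$ conjugates $\Delta$ and $M$ by the same permutation matrix. So the $c_i$ and the $b_j$ are symmetric functions, while $\delta$ is multiplied by the sign of the permutation. For odd $j$, the matrix $M^j$ is skew-symmetric, so $b_j=0$. Set
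$$F=k(c_1,\dots,c_m,b_0,\dots,b_{n-1})\subset k(x_1,\dots,x_n)^{S_n}.$$

\subsubsection{The eigenvalues of $M$ are distinct}
For $1\leq i\leq m$, substitute $x_{2i}=x_{2i-1}+\epsilon z_i$, where $\epsilon$ and the $z_i$ are new indeterminates. The entries of $\epsilon M$ are regular at $\epsilon=0$. There $\epsilon M$ becomes block diagonal, with eigenvalues $\pm\sqrt{-1}/z_i$ for $1\leq i\leq m$, together with $0$ if $n$ is odd. These are distinct. Hence the eigenvalues $y_1,\dots,y_n$ of $M$ are distinct. In particular $c_m\neq 0$.

\subsubsection{The field $F$ contains all symmetric functions}
By definition of $M$, one has
\begin{equation}\label{CM}
\Delta M-M\Delta+{\rm Id}=\mathbf{1}\mathbf{1}^{t}.
\end{equation}
We now exchange the roles of $\Delta$ and $M$. This is the self-duality of \cite{KKS78,Wil98}.

Pass to a basis of eigenvectors of $M$, and let $\Delta'$ be the matrix of $\Delta$ in this basis. The left side of \eqref{CM} then has diagonal entries $1$ and off-diagonal entries $(y_j-y_i)\Delta'_{ij}$. It has rank one, so its $(i,j)$ entry is $\alpha_i/\alpha_j$ for some non zero scalars $\alpha_1,\dots,\alpha_n$. After rescaling the eigenvectors, all its entries equal $1$. Hence
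$$\Delta'_{ij}=\frac{1}{y_j-y_i}\qquad(i\neq j).$$
The diagonal entries $q_1,\dots,q_n$ of $\Delta'$ form the unique solution of the Vandermonde system
$$\sum_{i=1}^n q_iy_i^j=b_j\qquad(0\leq j<n).$$
So $\Delta'$ has its entries in $F(y_1,\dots,y_n)$, which is a Galois extension of $F$. An element of the Galois group permutes the $y_i$. By uniqueness, it permutes the $q_i$ in the same way. It therefore conjugates $\Delta'$ by a permutation matrix. Thus the characteristic polynomial of $\Delta'$ has coefficients in $F$. This polynomial is $\prod_i(Z-x_i)$, whence
$$F=k(x_1,\dots,x_n)^{S_n}.$$

\subsubsection{The equality $\delta^2=c_m$}
If $n$ is even, then $\delta^2=\det M=c_m$. Suppose that $n$ is odd. The adjugate matrix $\adj(M)$ has trace $c_m$. It commutes with $M$, so $\tr(\adj(M)(\Delta M-M\Delta))=0$. Expanding the bordered determinant and using \eqref{CM}, we get
$$\delta^2=\mathbf{1}^{t}\adj(M)\mathbf{1}=\tr\big(\adj(M)\mathbf{1}\mathbf{1}^{t}\big)=\tr(\adj(M))=c_m .$$

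In both cases $\delta\neq 0$, so $\delta$ is invariant under $A_n$ but not under $S_n$. Hence $k(x_1,\dots,x_n)^{A_n}=F(\delta)$. Since $c_m=\delta^2$ and $b_j=0$ for odd $j$, this field is generated by the $m+\lceil n/2\rceil=n$ elements of the statement. Its transcendence degree is $n$, so they are algebraically independent. \qed

\subsection{Proof of theorem \ref{An}}

\subsubsection{Approximation}
The passage from rationality to the next lemma is Saltman's argument \cite[\S5]{Sal82}. We recall it because we also need it over $k(T)$.

\begin{lemma}\label{approx}
Let $F$ be a field of characteristic zero with finitely many pairwise inequivalent non trivial absolute values $v$, each given with a morphism $\rho_v:\GG_{F_v}\to A_n$. Then some morphism $\GG_F\to A_n$ restricts to a conjugate of $\rho_v$ for each $v$.
\end{lemma}

\begin{proof}
By theorem \ref{noether}, there is a dense $A_n$-stable open subset $W'\subset\mathbb{A}^n_F$ on which $A_n$ acts freely and such that $W=W'/A_n$ is isomorphic to an open subset of $\mathbb{A}^n_F$. By Hilbert's theorem 90, the twist of $\mathbb{A}^n$ by $\rho_v$ is an affine space over $F_v$. So the twist of $W'$ has an $F_v$-point. Its image in $W(F_v)$ is a point whose specialization morphism is conjugate to $\rho_v$. Conclude by (Kr) and weak approximation on $W$.
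\end{proof}

For part (1), add to $\cS$ one new prime for each conjugacy class of $A_n$, with an unramified morphism sending the Frobenius into that class. Apply lemma \ref{approx} to $F=k$. The image of the resulting morphism meets every conjugacy class, so it is $A_n$ by Jordan's lemma \cite{Jor72}.

\subsubsection{Local data for the cyclic subgroups}
We turn to part (2). Set $N=n!$. Let $I=\langle g\rangle$ be a cyclic subgroup of $A_n$ and let $e_1,\dots,e_l$ be the cycle lengths of $g$, fixed points included. The discriminant of $Y^e-a$ is $d_e\,a^{e-1}$, with $d_e=\pm e^e$. Set $d=d_{e_1}\cdots d_{e_l}$. Since $\sum_i(e_i-1)$ is even, the \'etale algebra
$$\prod_{i=1}^l k((s))[Y]/(Y^{e_i}-s)$$
has discriminant $d$ modulo squares. We make the discriminant a square as follows.

(a) If some $e_i$ is even, replace $s$ by $ds$ in that one factor, and set $k_I=k$.

(b) If all the $e_i$ are odd and two of them are equal, replace these two factors by the tensor product of one of them with $k[Z]/(Z^2-d)$, and set $k_I=k$.

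(c) If the $e_i$ are odd and distinct, extend the constants to $k_I=k(\sqrt d)$.

\noindent
After numbering the roots suitably, we obtain a morphism $\rho_I:\GG_{k_I((s))}\to A_n$ which maps the inertia group onto $I$. The extension it defines has residue field contained in $k(\mu_N,\sqrt[N]{d})$. This field is unramified at all primes not dividing $N$.

We claim that $k_I$ embeds in $k_\PP$ whenever $\PP\nmid N$ and $I$ is locally possible at $\PP$. Only case (c) needs a proof. Consider the \'etale $k_\PP$-algebra of degree $n$ given by a morphism $\GG_{k_\PP}\to A_n$ with inertia group $I$. The orbits of $I$ have distinct lengths, so $\GG_{k_\PP}$ preserves each of them. The algebra is thus a product of totally and tamely ramified extensions, which are defined by polynomials $Y^{e_i}-\pi_i$. As the $e_i$ are odd, its discriminant is $d$ modulo squares. Hence $d$ is a square in $k_\PP$, as claimed.

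\subsubsection{Construction of the extension}
There are only finitely many morphisms $\GG_{k_\PP}\to A_n$ with $\PP$ dividing $N$. By part (1), each of them is, up to conjugation, the restriction of some morphism $\tau:\GG_k\to A_n$.

Choose pairwise distinct closed points of $\mathbb{P}^1_k$: a point $t_I$ with residue field $k_I$ for each cyclic subgroup $I$, and a rational point $t_\tau$ for each of these morphisms $\tau$. Apply lemma \ref{approx} to $F=k(T)$, prescribing $\rho_I$ at $t_I$ and the unramified morphism $\GG_{k((s))}\to\GG_k\xrightarrow{\tau}A_n$ at $t_\tau$. Under the resulting morphism $\GG_{k(T)}\to A_n$, the image of $\GG_{\overline k(T)}$ contains a conjugate of every cyclic subgroup. By Jordan's lemma, this image is $A_n$. So the morphism defines a Galois extension $E/k(T)$ of group $A_n$ with $E/k$ regular.

Let $I$ be locally possible at $\PP$. If $\PP$ divides $N$, then $I$ is, up to conjugation, the inertia group at $\PP$ of the specialization at one of the points $t_\tau$. If $\PP\nmid N$, then $I$ is tame and so cyclic. By \S5.3.2, corollary \ref{branch} applies to a point $x$ above $t_I$ with stabilizer $I$. Theorem \ref{local} then provides a point of $\mathbb{P}^1(k_\PP)$ whose specialization has inertia group $I$. Lemma \ref{hilbert} completes the proof. \qed

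\begin{remark}
At the primes dividing $n!$, the proof gives more: for the extension of part (2), the completions of the specializations may be prescribed as well.
\end{remark}

\end{document}
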